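\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathfrak X}
\newcommand{\Y}{\mathfrak Y}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\Oo}{\mathcal O}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{H\'enon maps in the modular group action on real\\
$\SL(2)$--characters of surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goldman showed that the real characters of a one-holed torus with given boundary trace split into a part where the modular group acts properly and finitely many ergodic parts. We prove that no such splitting exists for any compact oriented surface with at least two boundary components and $\chi\le-2$. For an open set of boundary traces there is an invariant open set on which the action is conservative and has a continuum of ergodic components. With three or more boundary components, this set can be chosen to consist of representations which are hyperbolic on every simple closed curve. On the four-holed sphere, every area-preserving H\'enon map is a limit of return maps of the whole mapping class group.
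\end{abstract}

\section*{Introduction}

Let $M$ be a compact oriented surface with $n$ boundary components, and let $\Gamma$ be its pure mapping class group. For $t\in(\R-\{\pm2\})^n$, let $\X_t$ be the space of characters of absolutely irreducible representations $\pi_1(M)\to\SL(2,\R)$ with boundary traces $t$. This is a symplectic manifold, and $\Gamma$ preserves its symplectic measure.

Goldman \cite{G03} determined this action when $M$ is a one-holed torus. A representation either comes from a hyperbolic structure, and then $\Gamma$ acts properly near it, or it maps a simple closed curve to a non-hyperbolic element, and this produces ergodicity. That picture has been the model for the subject \cite{G06,CMS}, and the basic question is whether it holds for other surfaces.

To give the picture its weakest form, call the action \emph{tame} if, up to a null set, $\X_t$ is the union of a dissipative part and countably many ergodic invariant sets. Call a representation \emph{totally hyperbolic} if it maps every essential simple closed curve, peripheral or not, to a hyperbolic element.

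\begin{thmA}
Suppose that $n\ge2$ and $\chi(M)\le-2$. There is a nonempty open set $T\subset\R^n$ such that the $\Gamma$--action on $\X_t$ is not tame for any $t\in T$. More precisely, $\X_t$ contains a nonempty invariant open set $\Omega_t$ such that:
\begin{itemize}
\item the action on $\Omega_t$ is conservative;
\item some invariant subset of $\Omega_t$ of positive measure carries an invariant measurable function whose level sets are all null;
\item if $n\ge3$, every character in $\Omega_t$ is totally hyperbolic.
\end{itemize}
\end{thmA}

Bowditch \cite{Bo} asked whether a non-Fuchsian representation of a closed surface group must send a simple closed curve to a non-hyperbolic element. With hyperbolic boundary, one must at least exclude the characters near which $\Gamma$ acts properly. By Theorem~A, the answer is then still negative, on an open set.

The failure is not caused by an overlooked invariant which could be added to the list. The action contains the dynamics of the area-preserving H\'enon maps \cite{He}
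\[
H_\nu(\xi_0,\xi_1)=(\xi_1,\ \nu+2\xi_1-\xi_1^2-\xi_0).
\]

\begin{thmB}
Let $M$ be a four-holed sphere. There is $\phi\in\Gamma$ with the following property. Given $\nu\in\R$ and a closed square $Q\subset\R^2$, there are, for small $h>0$, boundary traces $t(h)\in(2,\infty)^4$ and analytic charts $J_h$ of $\X_{t(h)}$ such that:
\begin{itemize}
\item $J_h^{-1}\circ\phi\circ J_h$ converges to $H_\nu$ on $Q$, with all derivatives, as $h\to0$;
\item if the $\phi$--orbit of a character stays in $J_h(Q)$, then the character is totally hyperbolic, and its $\Gamma$--orbit meets $J_h(Q)$ only in its $\phi$--orbit.
\end{itemize}
\end{thmB}

So the horseshoes and invariant circles of H\'enon maps give invariant sets of the whole group.

The proofs use characters with very large traces. In this regime the boundedness of a sequence of traces reduces to a condition on the roots of a cubic polynomial, as in the anti-integrable limit of Aubry and Abramovici \cite{AA}. A H\'enon map appears when two roots collide. We follow the traces of all other simple curves through the Farey tree, in the manner of \cite{Bo,MPT}, and find that they are large. One boundary component has a free side, along which an arbitrary hyperbolic surface can be attached. This gives Theorem~A for $n\ge3$. The case $n=2$ uses a simpler mechanism, with elliptic boundary.

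Goldman \cite{G06} conjectured ergodicity on the non-Teichm\"uller components for closed surfaces. For results in that direction see March\'e--Wolff \cite{MW}, Lin \cite{Lin} and Wan \cite{Wan}, and for parabolic boundary Joshi--Ryu \cite{JR}. Maret \cite{Ma} proved ergodicity on the compact components in genus zero. Maloni, Palesi and Tan \cite{MPT} constructed domains of discontinuity for the four-holed sphere. With parabolic boundary, Yang \cite{Ya} and Ryu \cite{Ry} found non-Fuchsian representations which are hyperbolic on all nonperipheral simple curves. Yang's form a null set, while Ryu's have full measure in certain components. Brown \cite{Br} and Forni--Goldman--Lawton--Matheus \cite{FGLM} applied KAM theory to single mapping classes acting on unitary characters. In their setting the whole group is ergodic, so the other mapping classes destroy the islands. Here they do not.

Our results say nothing about closed surfaces, and they leave open the case $n=1$ in genus at least two.

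\medskip\noindent
{\bf Notation and terminology}\quad
A \emph{curve} is an essential nonperipheral simple closed curve, up to isotopy. An action is \emph{conservative} if it has no wandering set of positive measure. We write $f\sim g$ when $f/g\to1$. Two facts will be used repeatedly. First, the Hamiltonian flow of the trace of a curve is the twist flow along it \cite{G86}. Hence, if the curve is separating and the representation is irreducible on both sides, its trace has nonzero differential on $\X_t$. Second, the first two items of Theorem~A rule out tameness, since an invariant function is almost everywhere constant on an ergodic set.

\section{The modular group and the moduli space}

In this section and the next two, $W$ is a four-holed sphere, with
\[
\pi_1(W)=\langle K_1,K_2,K_3,K_4\mid K_1K_2K_3K_4=1\rangle .
\]
The facts recalled here can be found in \cite{G09,CL,MPT}.

\subsection{Trace coordinates}

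Let $t_i$ be the trace of $K_i$, and let $x,y,z$ be the traces of $K_1K_2$, $K_2K_3$, $K_1K_3$. These functions identify the $\SL(2,\mathbb C)$--character variety with the hypersurface
\begin{equation}\label{cubic}
x^2+y^2+z^2+xyz=Ax+By+Cz+D,
\end{equation}
where
\begin{gather*}
A=t_1t_2+t_3t_4,\qquad B=t_1t_4+t_2t_3,\qquad C=t_1t_3+t_2t_4,\\
D=4-t_1^2-t_2^2-t_3^2-t_4^2-t_1t_2t_3t_4 .
\end{gather*}
Let $\Y\subset\R^7$ be its set of real points. An irreducible character in $\Y$ with some trace greater than $2$ comes from a representation into $\SL(2,\R)$. For fixed $t$, the invariant area form is a multiple of $dx\wedge dz/(2y+xz-B)$.

\subsection{The tree}

The \emph{flips} $s_x,s_y,s_z$ each change one coordinate, replacing it by
\[
x'=A-yz-x,\qquad y'=B-xz-y,\qquad z'=C-xy-z
\]
respectively. They generate a free product of three groups of order two, and $\Gamma$ acts through the words of even length.

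The triples of curves meeting pairwise in two points are the vertices of a trivalent tree, on which the free product acts simply transitively. Every curve occurs at some vertex. Given a character, label each vertex by the traces $(x,y,z)$ of its three curves. Then crossing an edge changes the label by a flip, and the labels are the points of the orbit. We will not distinguish a vertex from its label.

\begin{lemma}\label{escape}
Suppose that an edge leads to a vertex with old coordinates $p,q$ and new coordinate $r$, where
\[
4\le|p|,|q|\le|r|,\qquad \big(\min(|p|,|q|)-3\big)|r|\ge\max(|A|,|B|,|C|).
\]
Then the same holds for every edge further on, and each new coordinate has at least twice the modulus of the preceding one.
\end{lemma}

\begin{proof}
Flipping $p$ gives $|p'|\ge|q||r|-|r|-\max(|A|,|B|,|C|)\ge2|r|$. The old coordinates are now $q,r$, so the hypotheses persist. The same applies to flipping $q$.
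\end{proof}

\subsection{Boundary traces}

Put $\Delta_{ij}(s)=s^2-t_it_js+t_i^2+t_j^2-4$. A representation of a pair of pants with boundary traces $t_i,t_j,s$ is reducible exactly when $\Delta_{ij}(s)=0$. If $t_i=2\cosh\ell_i$, the roots of $\Delta_{ij}$ are $2\cosh(\ell_i\pm\ell_j)$. Expanding and using \eqref{cubic} gives
\begin{equation}\label{quartic}
\begin{split}
\Delta_{14}(y)\Delta_{23}(y)&=(y^2-4)(y^2-By-D)+A^2+C^2-ACy\\
&=(x-x')^2+(z-z')^2-y(x-x')(z-z').
\end{split}
\end{equation}
We also need Okamoto's symmetry (see \cite{CL}).

\begin{lemma}\label{okamoto}
Replacing each $\ell_i$ by $\ell_i-\frac12(\ell_1+\ell_2+\ell_3+\ell_4)$ does not change $A,B,C,D$.
\end{lemma}

\begin{proof}
The substitution fixes $\ell_1-\ell_4$ and $\ell_2-\ell_3$, and interchanges $\ell_1+\ell_4$ with $-(\ell_2+\ell_3)$. So it preserves the polynomial $\Delta_{14}\Delta_{23}$, whose coefficients determine $B$ and $D$. The other two pairings of the indices give $A$ and $C$.
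\end{proof}

\section{The H\'enon limit}

\subsection{Scaling}

Fix
\[
k=\tfrac32,\qquad \beta=2k+1,\qquad \delta_0=-k^2-2k .
\]
For large $\Lambda$ and for $\delta$ near $\delta_0$, put $h=\Lambda^{-2}$ and
\begin{equation}\label{params}
A=C=k\Lambda^3,\qquad B=\beta\Lambda^2,\qquad D=\delta\Lambda^4 .
\end{equation}
We find boundary traces with these coefficients in Section~\ref{sec:bdry}. In the \emph{scaled coordinates} $(u,v,w)$, defined by $(x,y,z)=(\Lambda u,\Lambda^2v,\Lambda w)$, the surface \eqref{cubic} is
\begin{equation}\label{scaled}
h(u^2+w^2)+v^2+uvw=k(u+w)+\beta v+\delta,
\end{equation}
and the flips are given by
\begin{equation}\label{flips}
h(u+u')=k-vw,\qquad v+v'=\beta-uw,\qquad h(w+w')=k-uv .
\end{equation}
Multiply \eqref{scaled} by $v$ and use $(k-vw)(k-uv)=h^2(u+u')(w+w')$. For $v\neq0$, the equation of the surface becomes
\begin{equation}\label{star}
P(v)+hv(u^2+w^2)+h^2(u+u')(w+w')=0,
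\end{equation}
where $P(v)=v^3-\beta v^2-\delta v-k^2$. When $\delta=\delta_0$,
\[
P(v)=(v-k)^2(v-1).
\]
We study orbits along which $v$ alternates between the double root and the simple root. Let
\[
\psi=s_x\circ s_z\circ s_y,\qquad \phi=\psi^2\in\Gamma .
\]

\subsection{A three-term recurrence}

Near the points $(k,k,1)$ and $(1,1,k)$, the pair $(v,v')$ is a coordinate system on the surface. Indeed $u,w$ are determined by
\[
uw=\beta-v-v',\qquad h(u^2+w^2)-k(u+w)-\delta=vv',
\]
and the Jacobian at $h=0$ is $\pm k(u-w)\ne0$. These coordinates depend analytically on $(h,\delta)$ near $(0,\delta_0)$. The two points have coordinates $(k,1)$ and $(1,k)$.

Let $(v_-,v,v_+)$ be near one of the \emph{base triples} $(k,1,k)$ and $(1,k,1)$. Consider the following equations for $u,w,u',w'$:
\begin{equation}\label{system}
\begin{aligned}
uv&=k-h(w+w'), &\qquad uw'&=\beta-v-v_-,\\
vw&=k-h(u+u'), & u'w&=\beta-v-v_+ .
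\end{aligned}
\end{equation}
At $h=0$ they have the nondegenerate solution
\[
u=w=\frac kv,\qquad w'=\frac vk(\beta-v-v_-),\qquad u'=\frac vk(\beta-v-v_+),
\]
which therefore continues analytically in $h$. At the first base triple $(u,w,u',w')=(k,k,1,1)$, and at the second it is $(1,1,k,k)$. Let $F(v_-,v,v_+)$ be the left side of \eqref{star}, evaluated on this solution.

\begin{lemma}\label{recurrence}
If $h>0$ and $F(v_-,v,v_+)=0$, then $\psi$ maps the point with coordinates $(v_-,v)$ to the point with coordinates $(v,v_+)$. Furthermore
\begin{equation}\label{F}
F=P(v)+\frac{2hk^2}{v}+h^2F_2,
\end{equation}
where $F_2$ is analytic in $(v_-,v,v_+,h)$. At $h=0$, both derivatives $\partial F_2/\partial v_\pm$ equal $1-1/k$ at $(k,1,k)$, and both equal $1-k$ at $(1,k,1)$.
\end{lemma}

\begin{proof}
If $F=0$ then $(u,v,w)$ lies on the surface, by \eqref{star}. Comparing \eqref{system} with \eqref{flips} shows that $s_y,s_z,s_x$ act successively by
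\[
(u,v_-,w')\longmapsto(u,v,w')\longmapsto(u,v,w)\longmapsto(u',v,w).
\]
The first point has coordinates $(v_-,v)$ and the last has coordinates $(v,v_+)$.

Substituting $u=(k-h(w+w'))/v$ and $w=(k-h(u+u'))/v$ into the middle term of \eqref{star} gives \eqref{F}, with
\[
F_2\big|_{h=0}=\Big(u'-\frac kv\Big)\Big(w'-\frac kv\Big)-\frac{4k^2}{v^2}.
\]
Hence $\partial F_2/\partial v_-=1-vu'/k$ and $\partial F_2/\partial v_+=1-vw'/k$ at $h=0$.
\end{proof}

\subsection{Passing to the limit}\label{sec:limit}

Since $P'(1)=(k-1)^2\neq0$, the equation $F=0$ near $(k,1,k)$ has an analytic solution $v=\Phi(v_-,v_+)$. Its derivatives $\partial\Phi/\partial v_\pm$ are $h^2$ times analytic functions, whose value at the base point is $-1/(k(k-1))$. Near $(k,k,k)$ define
\[
G(v_0,v_1,v_2)=F\big(\Phi(v_0,v_1),\,v_1,\,\Phi(v_1,v_2)\big).
\]
Let $[v_0,v_1]$ denote the point of the surface with coordinates $(v_0,\Phi(v_0,v_1))$. For $h>0$ this is a chart, because $\partial\Phi/\partial v_+\ne0$. Applying Lemma~\ref{recurrence} twice,
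\begin{equation}\label{return}
G(v_0,v_1,v_2)=0\quad\Longrightarrow\quad \phi[v_0,v_1]=[v_1,v_2].
\end{equation}
By the chain rule, $\partial G/\partial v_0$ and $\partial G/\partial v_2$ are $h^4$ times analytic functions with base value $1/k$. Writing $g(v)=G(v,v,v)$, we obtain
\begin{equation}\label{G}
G(v_0,v_1,v_2)=g(v_1)+h^4\big((v_0-v_1)R_0+(v_2-v_1)R_2\big),
\end{equation}
where $R_0,R_2$ are analytic with base value $1/k$. Also
\begin{equation}\label{g}
g(v)=P(v)+\frac{2hk^2}v+h^2\cdot(\text{analytic}).
\end{equation}

As $P''(k)=2(k-1)\neq0$, the function $g$ has a nondegenerate critical point $v_*$ near $k$, analytic in $(h,\delta)$. At the base point, the critical value has derivative $-k$ with respect to $\delta$. So, given $\nu$, there is an analytic function $\delta=\delta(h)$ with $\delta(0)=\delta_0$ and
\[
g(v_*)=-\frac{h^8\nu}{k^2(k-1)} .
\]
From now on $\delta=\delta(h)$. Define
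\begin{equation}\label{chart}
v_j=v_*+\frac{h^4\xi_j}{k(k-1)},\qquad J_h(\xi_0,\xi_1)=[v_0,v_1].
\end{equation}
Any bounded subset of $\R^2$ lies in the domain of $J_h$ once $h$ is small.

\begin{proposition}\label{henon}
As $h\to0$, the maps $J_h^{-1}\circ\phi\circ J_h$ converge to $H_\nu$, with all derivatives, on bounded sets.
\end{proposition}

\begin{proof}
By \eqref{G}, the function $k^2(k-1)h^{-8}G$ extends analytically to $h=0$ in the variables $(\xi_0,\xi_1,\xi_2,h)$. Its value there is
\[
-\nu+\xi_1^2+\xi_0-2\xi_1+\xi_2 .
\]
Solve $G=0$ for $\xi_2$ and apply \eqref{return}.
\end{proof}

\section{Islands on the four-holed sphere}

Fix $\nu$ and $Q$. All limits below are taken as $h\to0$, and are uniform over characters in $J_h(Q)$. By Proposition~\ref{henon}, they also hold for the images of these characters under $\phi^{\pm1}$, since we may enlarge $Q$.

\subsection{Twelve vertices}

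Let $p_0\in J_h(Q)$. The six flips composing $\phi$ lead from $p_0$ through vertices $p_1,\dots,p_5$ to $\phi(p_0)$. The table lists these vertices and six others. An \emph{exit} is a flip at one of them which leads neither to another vertex of the table nor along the path of $\phi^{\pm1}$. The last column gives the limit of $k-vw$ for an exit $s_x$, and of $k-uv$ for an exit $s_z$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
\text{vertex}&\text{limit of }(u,v,w)&\text{exits}\\ \hline
p_0&(\frac32,\frac32,1)&s_z:-\frac34\\
p_1=s_yp_0&(\frac32,1,1)&s_x:\frac12\\
p_2=s_zp_1&(\frac32,1,\frac32)&\\
p_3=s_xp_2&(1,1,\frac32)&s_z:\frac12\\
p_4=s_yp_3&(1,\frac32,\frac32)&s_x:-\frac34\\
p_5=s_zp_4&(1,\frac32,1)&\\ \hline
q_0=s_yp_2&(\frac32,\frac34,\frac32)&s_x:\frac38,\quad s_z:\frac38\\
q_1=s_yp_5&(1,\frac32,1)&\\
q_2=s_xq_1&(\frac56,\frac32,1)&s_z:\frac14\\
q_3=s_yq_2&(\frac56,\frac53,1)&s_x:-\frac16,\quad s_z:\frac19\\
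q_4=s_zq_1&(1,\frac32,\frac56)&s_x:\frac14\\
q_5=s_yq_4&(1,\frac53,\frac56)&s_x:\frac19,\quad s_z:-\frac16
\end{array}
\]

\begin{lemma}\label{table}
The limits in the table are correct. For small $h$, the $y$--coordinate of $q_1$ is greater than that of $p_5$.
\end{lemma}

\begin{proof}
The limits of the $p_i$ are the base solutions of \eqref{system}. Once we know $q_2$ and $q_4$, all the other entries follow from $v'=4-uw-v$ and arithmetic.

Write $p_5=(u,v,w)$. Its three flips give $u'\to k$, $w'\to k$ and $v'$. By \eqref{chart} we have $g(v)=O(h^8)$ and $g'(v)=O(h^4)$. So \eqref{g} gives
\[
v\Big(2v-\beta+\frac{k^2}{v^2}\Big)=P'(v)-\frac{P(v)}v=\frac{4hk^2}{v^2}+O(h^2)=4h+o(h).
\]
On the other hand, \eqref{flips} gives
\[
uw=\frac{k^2}{v^2}-\frac{hk}{v^2}(u+u'+w+w')+O(h^2)=\frac{k^2}{v^2}-\frac{2(k+1)}k\,h+o(h).
\]
Therefore
\[
v-v'=2v+uw-\beta=-\frac{2(k-1)}k\,h+o(h)=-\frac23h+o(h),
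\]
which proves the last assertion. The first coordinate of $q_2$ is
\[
\frac{k-v'w}h-u=u'+\frac{(v-v')w}{h}\longrightarrow\frac32-\frac23=\frac56 .
\]
The computation for $q_4$ is symmetric.
\end{proof}

\subsection{Realizing the coefficients}\label{sec:bdry}

\begin{lemma}\label{bdry}
For small $h$ there are boundary traces $t(h)\in(2,\infty)^4$ with the coefficients \eqref{params}, such that
\[
t_1=m+m^{-1}\ \text{ with }\ m\to\sqrt k,\qquad t_2\sim t_3\sim\sqrt k\,\Lambda,\qquad t_4\sim\sqrt k\,\Lambda^2 .
\]
Furthermore $\Delta_{14}(y)\to+\infty$ at $p_5$, and $\Delta_{14}(y)\to k-1$ at $p_2$.
\end{lemma}

\begin{proof}
We first find another solution $\tilde t=(\Lambda^2\tau_1,\Lambda\tau_2,\Lambda\tau_3,\tau_4)$. The equations are
\begin{gather*}
\tau_1\tau_2+h\tau_3\tau_4=k,\qquad \tau_1\tau_3+h\tau_2\tau_4=k,\qquad \tau_1\tau_4+\tau_2\tau_3=\beta,\\
-\tau_1^2-\tau_1\tau_2\tau_3\tau_4-h(\tau_2^2+\tau_3^2)+h^2(4-\tau_4^2)=\delta .
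\end{gather*}
At $h=0$ they are solved by $\tau=(k,1,1,2)$. This solution is nondegenerate. Indeed, the first three equations express $\tau_2,\tau_3,\tau_4$ in terms of $\tau_1$, and the last becomes
\[
-s-\beta k^2/s+k^4/s^2=\delta,\qquad s=\tau_1^2 .
\]
The derivative of the left side at $s=k^2$ is $-(k-1)^2/k^2\neq0$. So a real solution $\tilde t$ exists for small $h$. Let $\tilde\Delta_{ij}$ be its polynomials.

At $p_5$ we have $x-x'\sim z-z'\sim(1-k)\Lambda$ and $y\sim k\Lambda^2$. Thus \eqref{quartic} is asymptotic to $-k(k-1)^2\Lambda^4$. Since $\tilde\Delta_{23}(y)\sim k(k-1)\Lambda^4$, we get
\begin{equation}\label{neg}
\tilde\Delta_{14}(y)\longrightarrow-(k-1)<0 .
\end{equation}
So $\tilde\Delta_{14}$ has positive discriminant $(\tilde t_1^{\,2}-4)(\tilde t_4^{\,2}-4)$, and hence $\tilde t_4>2$.

Write $\tilde t_i=2\cosh\ell_i$ with $\ell_i>0$, so that $\ell_4\to0$. The roots $r_\pm=2\cosh(\ell_1\pm\ell_4)$ of $\tilde\Delta_{14}$ are both asymptotic to $k\Lambda^2$, and $r_-<y<r_+$. Since $r_+-y=o(\Lambda^2)$, equation \eqref{neg} implies
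\begin{equation}\label{gap}
\Lambda^2(y-r_-)\longrightarrow+\infty .
\end{equation}

Let $t(h)$ be obtained from $\tilde t$ by Lemma~\ref{okamoto}. The asymptotics of the $t_i$ follow from $e^{\ell_1}\sim k\Lambda^2$, $e^{\ell_2}\sim e^{\ell_3}\sim\Lambda$ and $e^{\ell_4}\to1$. The roots of the new $\Delta_{14}$ are $r_-$ and $2\cosh(\ell_2+\ell_3)\sim\Lambda^2$. So \eqref{gap} gives $\Delta_{14}(y)\to+\infty$ at $p_5$.

At $p_2$ we have $x-x'\sim z-z'\sim(k-1)\Lambda$ and $y\sim\Lambda^2$. Then \eqref{quartic} is asymptotic to $-(k-1)^2\Lambda^4$, while $\Delta_{23}(y)\sim(1-k)\Lambda^4$. Hence $\Delta_{14}(y)\to k-1$.
\end{proof}

Since $\Delta_{14}(y)\neq0$, our characters are irreducible. Thus $J_h(Q)\subset\X_{t(h)}\subset\Y$.

\subsection{The whole orbit}

\begin{proposition}\label{orbit}
For small $h$, the set $J_h(Q)$ has a neighborhood $\N$ in $\Y$ with the following property. If the $\phi$--orbit of a character lies in $\N$, then every curve has trace of modulus at least $\Lambda/2$, and the $\Gamma$--orbit meets $\N$ only in the $\phi$--orbit.
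\end{proposition}

\begin{proof}
For small $h$, the scaled coordinates of the twelve vertices are within $1/100$ of their limits. By \eqref{flips}, every exit produces a trace of modulus greater than $\Lambda^3/10$. These are finitely many strict inequalities, so they hold on a neighborhood $\N$ of $J_h(Q)$. We choose $\N$ so small that its characters are irreducible, with $t_i>2$ and $|A|,|B|,|C|<2\Lambda^3$.

At an exit, the two old coordinates have moduli between $\Lambda/2$ and $2\Lambda^2$. So Lemma~\ref{escape} applies when $\Lambda$ is large.

Now let the $\phi$--orbit lie in $\N$. The tree consists of one copy of the table for each power of $\phi$, together with the branches beyond the exits. This gives the bound on traces. The only vertices within $1/100$ of $(\frac32,\frac32,1)$ are the copies of $p_0$, which gives the second assertion.
\end{proof}

Propositions~\ref{henon} and~\ref{orbit} prove Theorem~B.

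\subsection{Invariant circles}\label{sec:kam}

We use Moser's twist theorem in the following form \cite[\S\S32--34]{SM}, \cite{Po}. Let $f$ be an analytic area-preserving map with an elliptic fixed point. Suppose that the multiplier is not a root of unity of order at most four, and that the first Birkhoff invariant is nonzero. Then every neighborhood $U$ of the fixed point contains a set of positive measure which is a union of invariant circles with distinct rotation numbers. Moreover there is a neighborhood of the fixed point whose full orbit stays in $U$, under $f$ and under every area-preserving map sufficiently close to $f$. The hypotheses are open conditions on the $3$--jet of $f$ among area-preserving maps.

Take $\nu=9/16$. Then $H_\nu$ fixes $(\frac34,\frac34)$. With $\xi_j=\frac34+\eta_j$, its orbits satisfy
\[
\eta_{j+1}+\eta_{j-1}=\tfrac12\eta_j-\eta_j^2 .
\]
The multipliers are $e^{\pm i\theta}$ with $\cos\theta=\frac14$, so there is no resonance of order at most four. Substitute
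\[
\eta_j=r\cos j\omega+r^2(c_0+c_2\cos2j\omega)+O(r^3).
\]
The terms of order $r^2$ give $c_0=-\frac13$ and $c_2=\frac29$. The first harmonic at order $r^3$ then gives
\[
2\cos\omega=\tfrac12-(2c_0+c_2)r^2+\cdots=\tfrac12+\tfrac49r^2+\cdots .
\]
So the first Birkhoff invariant is nonzero.

Fix a square $Q$ centered at the fixed point, and fix $h$ small. By Proposition~\ref{henon}, $\phi$ has a fixed point in the interior of $J_h(Q)$ satisfying Moser's hypotheses. Near this point $(t,x,z)$ are coordinates on $\Y$, because $y\ne y'$. So $\phi$ is an analytic family of area-preserving maps with parameter $t$. Hence the fixed point has an open neighborhood $V$ in $\Y$ such that
\[
\D=\bigcup_{j\in\mathbb Z}\phi^j(V)
\]
is relatively compact in $\N$. The set $\D$ is open and $\phi$--invariant.

\begin{proof}[Proof of Theorem A for the four-holed sphere]
For $t$ near $t(h)$, the fixed point persists in $V$ and still satisfies Moser's hypotheses. Let $\D_t=\D\cap\X_t$ and $\Omega_t=\Gamma\cdot\D_t$.

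By Proposition~\ref{orbit}, $\Omega_t$ consists of totally hyperbolic characters. As $\D_t$ has finite area, the action is conservative by Poincar\'e recurrence. Again by Proposition~\ref{orbit}, every $\phi$--invariant function on a $\phi$--invariant subset of $\D_t$ extends to a $\Gamma$--invariant function on the $\Gamma$--orbit of that subset. Apply this to the rotation number on the union of the invariant circles.
\end{proof}

\section{Three or more boundary components}

We now attach a hyperbolic surface to $W$ along $K=K_1$. This requires control of the simple arcs of $W$ with both ends on $K$.

\subsection{A free half-plane}

Each curve $\gamma\subset W$ bounds a pair of pants together with $K$ and one other boundary component $K_j$. Let $e_\gamma\in\pi_1(W)$ be the conjugate of $K_j$ such that $K$, $e_\gamma$ and $Ke_\gamma$ represent the boundary of this pair of pants. It is unique up to conjugation by powers of $K$. The essential simple arcs from $K$ to $K$ are represented by the double cosets $\langle K\rangle e_\gamma^{\pm1}\langle K\rangle$.

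\begin{proposition}\label{free}
For small $h$, the neighborhood $\N$ can be chosen so that the following holds. Suppose that the $\phi$--orbit of the character of $\rho$ lies in $\N$. Then one of the two closed half-planes $H$ bounded by the axis of $\rho(K)$ satisfies
\[
\rho(e_\gamma)^{\pm1}H\cap H=\emptyset\qquad\text{for every curve }\gamma .
\]
\end{proposition}

We call $H$ the \emph{free half-plane}. It is the side of the axis which does not contain $\rho(e_\gamma)H$, for any one $\gamma$. Thus it is unique and varies continuously with $\rho$.

To prove the proposition, normalize
\[
\rho(K)=\begin{bmatrix}m&0\\0&m^{-1}\end{bmatrix},\qquad
\rho(e_\gamma)=\begin{bmatrix}a&b\\c&d\end{bmatrix},\qquad \mu=m-m^{-1}>0 .
\]
The entries $a,d$ and the sign of $c$ depend only on $\gamma$. If $s=\tr\rho(\gamma)$, then $a+d=t_j$ and $ma+d/m=s$. Therefore
\begin{equation}\label{entries}
a=\frac{s-t_j/m}\mu,\qquad d=\frac{mt_j-s}\mu,\qquad ad=1-\frac{\Delta_{1j}(s)}{\mu^2}.
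\end{equation}
In particular $ad<0$ exactly when $s\notin[t_j/m,\,mt_j]$. In scaled coordinates this interval converges to $[1,k]$ for each of $x,y,z$, by Lemma~\ref{bdry}.

At any vertex, the elements $e_1,e_2,e_3$ of the three curves can be chosen and ordered so that $Ke_1e_2e_3=1$. This holds at the base vertex, and the mapping classes preserving $K$ are transitive on vertices. The diagonal entries of $\rho(e_1e_2)=\rho(K^{-1}e_3^{-1})$ give
\begin{equation}\label{offdiag}
b_1c_2=d_3/m-a_1a_2,\qquad c_1b_2=ma_3-d_1d_2 .
\end{equation}
The indices may be permuted cyclically, at the cost of conjugating by $K$. Multiplying the two equations and using $bc=ad-1$ yields the symmetric relation
\begin{equation}\label{sym}
a_1d_1+a_2d_2+a_3d_3=1+m\,a_1a_2a_3+d_1d_2d_3/m .
\end{equation}
Suppose that flipping the third curve changes $(a_3,d_3)$ to a different pair $(a_3',d_3')$, and let $\bar t=a_3+d_3=a_3'+d_3'$. Regarding \eqref{sym} as a quadratic equation in $a_3$, and then in $d_3$, gives
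\begin{equation}\label{exchange}
\begin{aligned}
a_3a_3'&=1-a_1d_1-a_2d_2+\bar t\,d_1d_2/m,\\
d_3d_3'&=1-a_1d_1-a_2d_2+\bar t\,m\,a_1a_2 .
\end{aligned}
\end{equation}

In the next two lemmas the conditions at the twelve vertices are strict inequalities. We verify them on $J_h(Q)$, and then shrink $\N$ so that they, and the asymptotic bounds on the $t_i$, hold there too.

\begin{lemma}\label{ad}
Every curve has $ad<0$.
\end{lemma}

\begin{proof}
We begin with the $y$--curves on the path. Since $\mu^2\to(k-1)^2/k<k-1$, Lemma~\ref{bdry} and \eqref{entries} give $ad<0$ for both. The one with $v\to k$ has $a>0>d$, and the one with $v\to1$ has $a<0<d$.

Each other curve on the path is one of the two curves common to $p_0,p_1$, or to $p_3,p_4$, in some period. Of these two, one has scaled trace tending to $k$, and we give it the index $1$. The other has scaled trace tending to $1$, and we give it the index $2$. By \eqref{entries}, $a_1\sim d_2\sim\sqrt k\,\Lambda$.

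The flip across this edge interchanges $y$--curves of the two kinds. So both left sides in \eqref{exchange} are negative, and consequently
\[
(\lambda_1-1)a_1d_1-a_2d_2<0,\qquad (\lambda_2-1)a_2d_2-a_1d_1<0,
\]
where
\[
\lambda_1=\frac{t_4d_2}{ma_1}\to+\infty,\qquad \lambda_2=\frac{t_4ma_1}{d_2}\to+\infty .
\]
Add $\lambda_2-1$ times the first inequality to the second. This gives $a_1d_1<0$. Similarly $a_2d_2<0$.

The new curve at $q_1$ has larger trace than the $y$--curve at $p_5$, by Lemma~\ref{table}. So its trace also exceeds $mt_4$. The new curves at the other $q_i$ have scaled traces tending to $\frac34$, $\frac56$ or $\frac53$, all outside $[1,\frac32]$. Beyond the exits, new traces have modulus greater than $\Lambda^3/10>mt_j$.
\end{proof}

It follows that $bc=ad-1<0$. Put $\sigma(\gamma)=\sgn(ac)$.

\begin{lemma}\label{sigma}
The sign $\sigma(\gamma)$ does not depend on $\gamma$.
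\end{lemma}

\begin{proof}
Consider a vertex, with $\{i,j,l\}=\{1,2,3\}$. Since $bc<0$ for each curve, \eqref{offdiag} gives
\[
\sgn(c_ic_j)=\sgn(a_ia_j-d_l/m)=\sgn(d_id_j-ma_l).
\]
Also $\sgn(a_ia_j)=\sgn(d_id_j)$ and $a_ld_l<0$. Hence:
\begin{enumerate}
\item[(i)] if $a_1a_2a_3>0$, all three curves have the same $\sigma$;
\item[(ii)] if $|a_ia_j|>|d_l|/m$ or $|d_id_j|>m|a_l|$, then $\sigma_i=\sigma_j$.
\end{enumerate}

The entry $a$ is positive when the limiting scaled trace is at least $\frac32$, and negative when it is at most $1$. So (i) applies at $p_1,p_3,p_5$ and at $q_1,\dots,q_5$. Every curve on the path occurs at a copy of $p_1$, $p_3$ or $p_5$, and successive such vertices share a curve. Thus $\sigma$ is constant on the curves of the path and of $q_1,\dots,q_5$.

At $q_0$, the new curve has $|a|$ of order $\Lambda^2$. The two old curves have $a$ of order $\Lambda$ and $d=o(\Lambda)$. So (ii) applies.

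Finally consider a vertex beyond an exit, with new curve $i$ of trace $s$. Then $|s|>\Lambda^3/10$, and $|s|$ is the largest modulus of a trace at the vertex. We have $0.4<\mu<0.42$ and all boundary traces are less than $2\Lambda^2$. So \eqref{entries} gives, for large $\Lambda$,
\[
|a_i|,|d_i|\ge|s|,\qquad |a_l|,|d_l|\le5|s| .
\]
One of $|a_j|,|d_j|$ is at least $\Lambda/2$, since $a_j+d_j$ is one of $t_2,t_3,t_4$. So (ii) applies again. The lemma follows by induction on the distance from the path.
\end{proof}

\begin{proof}[Conclusion of proof of Proposition~\ref{free}]
After conjugating by a reflection if necessary, $\sigma=-1$ for all curves. Since $ad<0$ and $bc<0$, the four numbers
\[
a/c,\qquad b/d,\qquad -d/c,\qquad -b/a
\]
are negative. The first two are the images of $\infty$ and $0$ under $\rho(e_\gamma)$, and the third is its pole. So $\rho(e_\gamma)$ maps $[0,\infty]$ into $(-\infty,0)$. Let $H$ be the half-plane spanning $[0,\infty]$. Then $\rho(e_\gamma)H\cap H=\emptyset$, and hence also $\rho(e_\gamma)^{-1}H\cap H=\emptyset$.
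\end{proof}

From now on, $h$ and $\D$ are chosen as in Section~\ref{sec:kam}, using this smaller $\N$. The translation length of $\rho(K)$ is close to $\log\frac32$, so we may assume it is less than $\frac12$ on $\D$.

\subsection{Gluing}

Suppose that $n\ge3$, that $\chi(M)\le-2$, and that $M$ is not a four-holed sphere. Write $M=W\cup_KM'$, where $K_2,K_3,K_4$ lie in $\partial M$. Then $\chi(M')<0$. Let $\Oo$ be the set of characters of representations $\rho$ of $\pi_1(M)$ such that:
\begin{itemize}
\item after a change of signs, the character of $\rho|_W$ lies in $\D$;
\item $\rho|_{M'}$ is the holonomy of a hyperbolic structure with geodesic boundary, of either orientation, in which every curve has length greater than $\frac12$;
\item the convex hull of the limit set of $\rho|_{M'}$ lies in the free half-plane $H$ of $\rho|_W$.
\end{itemize}

This set is open. To see that it is nonempty, start with a character in $\D$. Give $M'$ a hyperbolic structure with the correct length for $K$, arbitrary lengths for the other boundary components, and a pants decomposition by curves of length $1$. By the collar lemma \cite{Bu}, the second condition holds. One of the two orientations puts this surface on the side of $H$. Glue in $\operatorname{PSL}(2,\R)$, and lift to $\SL(2,\R)$, which is possible because $\pi_1(M)$ is free.

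The boundary traces obtained in this way fill an open set $T$, on which all $|t_i|>2$.

\begin{lemma}\label{systole}
Let $\rho$ have character in $\Oo$. Every curve of $M$ other than $K$ is mapped to a hyperbolic element of translation length greater than $\frac12$.
\end{lemma}

\begin{proof}
For curves in $W$ this is Proposition~\ref{orbit}, and for curves in $M'$ it is part of the definition. A curve crossing $K$ is represented by a product
\[
e_1f_1\cdots e_rf_r,\qquad r\geq1,
\]
where each $e_i$ represents an essential simple arc of $W$, and $f_i\in\pi_1(M')-\langle K\rangle$.

Let $H'$ be the closed half-plane opposite to $H$. By Proposition~\ref{free}, each $\rho(e_i)$ maps $H$ into $H'$. Each $\rho(f_i)$ maps $H'$ into $H$. Its image is at distance greater than $1$ from the axis of $\rho(K)$, by the collar lemma. So the product maps $H'$ into itself, and its image is at distance greater than $1$ from $\partial H'$. Such an isometry is hyperbolic, and its axis crosses $\partial H'$ and the image of $\partial H'$. Its translation length is therefore greater than $1$.
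\end{proof}

\begin{proof}[Conclusion of proof of Theorem A for $n\ge3$]
For $t\in T$, let $\Omega_t=\Gamma\cdot(\Oo\cap\X_t)$. By Lemma~\ref{systole}, its characters are totally hyperbolic, and each has a unique curve of length less than $\frac12$. The length of this curve is a $\Gamma$--invariant function on $\Omega_t$. On $\Oo\cap\X_t$ it is the length of $K$, which has nonzero differential. So its level sets are null.

Extend $\phi$ to a mapping class $\hat\phi$ of $M$ supported in $W$, and let $\tau_K$ be the Dehn twist about $K$. These elements commute. Both preserve the character of $\rho|_{M'}$, and both preserve $\Oo$, since $\D$ is $\phi$--invariant and the free half-plane does not depend on the marking of $W$.

Consider the part of $\Oo\cap\X_t$ on which $\rho|_{M'}$ lies in a fixed compact set of hyperbolic structures. A character there is determined by the two restrictions and a real twist parameter, and $\tau_K$ translates this parameter by the length of $K$. As $\D$ is relatively compact, the quotient by $\langle\tau_K\rangle$ has finite measure. Poincar\'e recurrence for $\hat\phi$ on this quotient shows that it contains no $\Gamma$--wandering set of positive measure. Countably many such parts cover $\Oo\cap\X_t$, so the action on $\Omega_t$ is conservative.
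\end{proof}

\section{Two boundary components}

The remaining case uses a single elliptic curve in place of $\phi$. We construct an open set on which the rotation angle of this curve is invariant under all of $\Gamma$.

\subsection{Cone surfaces}

Write $M=P\cup_\gamma M'$, where $P$ is a pair of pants bounded by $\gamma$ and the two boundary components $K_1,K_2$ of $M$. Then $\chi(M')<0$. Collapse $\gamma$ to a point, and give $M'$ a hyperbolic structure with a cone point of angle $\theta<\pi$ there.

We use the following properties of such structures \cite{DP}. Curves, and essential simple arcs based at the cone point, have geodesic representatives whose interiors avoid the cone point. Disjoint arcs have representatives which do not cross. The cone point has an embedded neighborhood whose radius tends to infinity as $\theta\to0$.

Choose $\epsilon>0$ so small that the following holds. A bi-infinite sequence of geodesic segments in the hyperbolic plane, each of length at least $1$, is a quasigeodesic whenever the final unit tangent vector of each segment is within $2\epsilon$ of the initial unit tangent vector of the next. Choose $\theta_0<\epsilon$ so that all the arcs above have length at least $1$ when $\theta<\theta_0$.

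Let $\Oo$ be the set of characters of representations $\rho$ such that:
\begin{itemize}
\item $\rho|_{M'}$ is the holonomy of a cone structure with $\theta<\theta_0$;
\item $\rho(K_1)$ does not fix the fixed point $o$ of $\rho(\gamma)$;
\item for every unit tangent vector $\zeta$ at $o$, both $\rho(K_1)^{\pm1}\zeta$ are within distance less than $\epsilon$ of $-\zeta$.
\end{itemize}
The last condition says that $\rho(K_1)$ is nearly the half-turn about $o$. The set $\Oo$ is open, since cone structures persist under deformation of the holonomy. It is nonempty, since $\rho(K_1)$ may be chosen freely.

The boundary trace map is a submersion at irreducible representations with noncentral boundary values. So the image of $\Oo$ contains an open set $T$ on which all $t_i\neq\pm2$.

\begin{lemma}\label{cone}
If $\rho$ has character in $\Oo$, every curve other than $\gamma$ is mapped to a hyperbolic element.
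\end{lemma}

\begin{proof}
Curves in $M'$ have geodesic representatives, so consider a curve $\alpha$ crossing $\gamma$ minimally. Lift it to the universal cover of $M$. Replace each of its arcs in a lift of $M'$ by the developed geodesic representative. We obtain a sequence of segments of length at least $1$, which is shifted by $\rho(\alpha)$.

Consider one passage through $P$. The arc of $\alpha$ and one of the two intervals of $\gamma$ between its ends form a simple loop around $K_1$. So, after translating, the lifted arc runs from a point $p$ on the line $\tilde\gamma$ to a point $e\cdot q$. Here $e=\gamma^jK_1^{\pm1}\gamma^{-j}$ for some $j$, and $q$ lies on $\tilde\gamma$ between $\gamma^{-1}p$ and $\gamma p$.

Let $\zeta_p,\zeta_q$ be the directions at $o$ of the geodesic representatives of the lifted arcs of $\alpha\cap M'$ which start at $p$ and $q$. Since $\alpha$ is simple, the arc at $q$ lies between the arcs at $\gamma^{-1}p$ and $\gamma p$. Hence $\zeta_p$ and $\zeta_q$ differ by at most $\theta$.

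The incoming segment ends with tangent vector $-\zeta_p$, and the outgoing segment starts with $\rho(e)\zeta_q$. As $\rho(\gamma)$ is a rotation about $o$, the latter is within $\epsilon$ of $-\zeta_q$. So the two vectors are within $2\epsilon$ of each other. The sequence is a quasigeodesic, and $\rho(\alpha)$ is hyperbolic.
\end{proof}

\begin{proof}[Conclusion of proof of Theorem A]
For $t\in T$, let $\Omega_t=\Gamma\cdot(\Oo\cap\X_t)$. By Lemma~\ref{cone}, each character in $\Omega_t$ has exactly one elliptic curve. The modulus of its trace is a $\Gamma$--invariant function. Its level sets are null, because $\rho$ is irreducible on both sides of $\gamma$.

The twist flow along $\gamma$ conjugates $\rho|_P$ by rotations about $o$. It preserves $\Oo$, and its orbits are circles, on which the Dehn twist about $\gamma$ acts by rotation. Thus $\Oo\cap\X_t$ is a countable union of sets of finite measure invariant under this Dehn twist. By Poincar\'e recurrence, the action on $\Omega_t$ is conservative.
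\end{proof}

\end{document}
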